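\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\coker}{coker}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\Gl}{\mathbf{Gl}}
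\newcommand{\rep}[2]{R_{#1}(#2)}
\newcommand{\clorbit}[1]{\overline{\mathcal{O}}_{#1}}

\begin{document}

\title{On rank varieties and orbit closures for wild algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that rank conditions do not describe orbit closures of modules, even asymptotically. Every wild algebra over an algebraically closed field of characteristic zero has modules $M$ and $N$, with $N$ in the rank variety of $M$, such that the rank distance from $N^r\oplus Z$ to the orbit closure of $M^r\oplus Z$ grows linearly in $r$, uniformly in $Z$. The obstruction is a rank inequality which holds for matrices over every field of characteristic zero, but fails in a tracial von Neumann algebra. Thus the rank-metric analogue of the Connes embedding problem has a negative answer in characteristic zero. The main tool is a unitarisation theorem for almost flat connections on expanding complexes.
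\end{abstract}
\maketitle

\section{Introduction}

A classical result of Gerstenhaber \cite{Ger} describes the closure of a conjugacy class of nilpotent matrices by upper bounds on the ranks of powers. Conditions of this kind make sense for modules over any finite-dimensional algebra $A$ over an algebraically closed field $\K$. Write $\rep{A}{d}$ for the variety of $A$-modules with dimension vector $d$, and $[U,M]=\dim\Hom_A(U,M)$. The \emph{rank variety} of $M\in\rep{A}{d}$ is
\[\mcC_M=\{N\in\rep{A}{d}\mid [U,N]\geq[U,M]\text{ for all $A$-modules }U\}.\]
It is closed, and contains the orbit closure $\clorbit{M}$. In this paper we measure how far apart these two varieties can be.

They coincide when $A$ is representation-finite \cite{Zw1} or tame concealed \cite{Bo}, and for arbitrary $A$ when $M$ is gen-finite \cite{Zw2}. Extending work of Crawley-Boevey and Sauter \cite{CBS}, Pressland and Sauter \cite{PS} realise every rank variety as an affine quotient, and use this coincidence to desingularise the orbit closures of gen-finite modules. An example of Carlson \cite{Rie} shows that $\mcC_M\neq\clorbit{M}$ in general; see also \cite{DKMV}. In that example the failure is mild, since it disappears after a common summand $Z$ is added to both modules. This led to the notion of virtual degeneration, and to the question of whether rank conditions characterise it \cite{Rie,Sma}. Passing to direct powers can also produce new degenerations \cite{Nor}.

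We allow both of these modifications, and in addition an error. For $X,X'\in\rep{A}{d}$, let $\dist(X,X')$ be the maximum over $\alpha\in A$ of the rank of the linear map $X(\alpha)-X'(\alpha)$. The distance from $N^r\oplus Z$ to $\clorbit{M^r\oplus Z}$ is trivially at most $r\dim M$. One might hope that for $N\in\mcC_M$ it can be made $o(r)$, so that rank conditions would at least describe orbit closures asymptotically. Our main result is that the trivial bound has the correct order.

\begin{thm*}[Theorem~\ref{main}]
\label{intro-main}
Let $A$ be a wild algebra over an algebraically closed field of characteristic zero. Then there are $A$-modules $M$ and $N\in\mcC_M$, and a constant $c>0$, such that
\[\dist(N^r\oplus Z,\clorbit{M^r\oplus Z})\geq cr\]
for every $r\geq1$ and every $A$-module $Z$.
\end{thm*}

To prove this we need an invariant which is additive, semicontinuous and insensitive to perturbations of small rank, but which is not a limit of the usual rank conditions. Natural candidates come from \emph{Sylvester rank functions} \cite{Sch}, the real-valued functions on matrices over a ring having the formal properties of rank. Every $n$-dimensional representation gives one, on dividing ranks by $n$, and we call pointwise limits of these \emph{approximable}. Whether every Sylvester rank function on a free algebra is approximable is the rank-metric analogue of the Connes embedding problem and the Aldous--Lyons conjecture; see \cite{AP,Elek} for this circle of ideas. Those two problems have negative answers \cite{JNVWY,BCLV}. However, these answers concern unitary and permutation matrices, whereas an approximation in rank may use arbitrary matrices with no bound on their norms. We prove the following, without using either result.

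\begin{thm*}[Theorem~\ref{inequality}]
\label{intro-inequality}
There are non-commutative polynomials $f_1,\dotsc,f_m$ with integer coefficients, having a common zero in a tracial von Neumann algebra, and a constant $C$, such that
\[\sum_{j=1}^m\rk f_j(X)\geq n/C\]
for every tuple $X$ of $(n\times n)$-matrices over a field of characteristic zero. In particular, some Sylvester rank function on a free $\CC$-algebra is not approximable.
\end{thm*}

This also gives a finitely generated algebra which has a faithful Sylvester rank function, but is not linear sofic in the sense of Arzhantseva and P\u{a}unescu \cite{AP}. Stably finite algebras that are not linear sofic were found by Greenfeld, but we know of no earlier example with a faithful rank function.

We now outline the argument. A connection $a$ on a finite $2$-dimensional simplicial complex assigns an invertible matrix to each oriented edge. Its defect $\delta(a)$ is the sum, over all faces, of the rank by which the holonomy differs from the identity. The key step is that, if the links of the complex are good enough expanders, then a small defect forces the connection to be almost unitary.

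\begin{thm*}[cf.\ Theorem~\ref{unitarise}]
\label{intro-unitarise}
Let $a$ be a complex connection on an expanding complex, and let $0<\eta\leq\frac12$. After a change of basis at each vertex, every matrix of $a$ is the sum of a unitary matrix, a matrix of operator norm at most $2\eta$, and a matrix of rank at most $1000\,\delta(a)/\eta^2$.
\end{thm*}

It follows that the holonomy around a fixed loop cannot be close in rank to a scalar lying off the unit circle. Since ranks are invariant under field automorphisms, the same is true for a scalar which merely has a Galois conjugate off the circle. On the other hand, for a suitable expanding complex and loop, every scalar on the circle is the holonomy of a flat unitary connection with values in a tracial von Neumann algebra. Theorem~\ref{intro-inequality} follows by taking a conjugate of a Salem number.

Several of the ingredients have precedents. The local-to-global argument is Garland's method \cite{Gar}, in the form used by \.Zuk \cite{Zuk} and, for harmonic maps, by Wang \cite{Wang}; for $\delta(a)=0$, Theorem~\ref{intro-unitarise} is a fixed point theorem of the kind proved there. We choose bases as in Kempf--Ness theory \cite{KN}, but with an energy whose gradient is bounded, so that errors of small rank remain small. Rescaling followed by a trace estimate is also the method behind rank bounds for design matrices \cite{BDWY,DGOS}. Our construction of traces adapts one of Chifan, Drimbe and Ioana \cite{CDI}. Galois conjugation is used in the study of sofic approximations in \cite{Thom}, and central extensions of $p$-adic lattices obstruct approximation in the Frobenius norm in \cite{DGLT}.

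Our methods say nothing in positive characteristic. Nor do we construct a group that is not linear sofic, although we show in Corollary~\ref{groups} that any group which is not hyperlinear gives rise to one.

The paper is organised as follows. Theorem~\ref{intro-unitarise} is proved in Section~\ref{s:connections}, and the complexes to which we apply it are built in Section~\ref{s:traces}. These are combined in Section~\ref{s:inequalities} to prove Theorem~\ref{intro-inequality}. In Section~\ref{s:wild} we explain how to detect ranks of matrix pencils over an arbitrary wild algebra. We deduce Theorem~\ref{intro-main} in Section~\ref{s:orbits}, and end in Section~\ref{s:example} with the case of quivers.

Throughout, maps and paths are composed from right to left. For complex matrices we write $\langle x,y\rangle=\tr(x^*y)$ and $\|x\|^2=\langle x,x\rangle$; the operator norm is always referred to by name. Modules over finite-dimensional algebras are finite-dimensional left modules unless we say otherwise.

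\section{Almost flat connections}
\label{s:connections}

In this section we prove the unitarisation theorem. By a \emph{complex} we mean a finite connected $2$-dimensional simplicial complex in which every edge lies in a face. We write $m(vw)$ for the number of faces containing the edge $\{v,w\}$. The \emph{link} of a vertex $v$ is the graph whose vertices are the neighbours of $v$, with an edge $\{w,w'\}$ for each face $\{v,w,w'\}$. The degree of $w$ in this graph is $m(vw)$.

\begin{dfn}
\label{expanding}
A complex is \emph{expanding} if, for each vertex $v$ and each real function $\xi$ on the vertices of its link with $\sum_wm(vw)\xi(w)=0$, we have
\[2\sum_{\{w,w'\}}\xi(w)\xi(w')\leq\frac1{108}\sum_wm(vw)\xi(w)^2,\]
the first sum being over the edges of the link.
\end{dfn}

\begin{dfn}
A \emph{connection} $a$ with values in a group $G$ assigns an element $a_{wv}\in G$ to each oriented edge $v\to w$, in such a way that $a_{vw}=a_{wv}^{-1}$. For an edge path $\beta$, we write $a(\beta)$ for the product of these elements along $\beta$. The connection is \emph{flat} if $a(\partial\sigma)=1$ for every face $\sigma$. For a family $g=(g_v)$ of elements of $G$, we call $g\cdot a=(g_wa_{wv}g_v^{-1})$ \emph{equivalent} to $a$.

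When $G$ is the group $\Gl_n$ over a field, we say that $a$ has \emph{size} $n$, and define its \emph{defect} by
\[\delta(a)=\sum_\sigma\delta_\sigma,\qquad\delta_\sigma=\rk(a(\partial\sigma)-1).\]
The number $\delta_\sigma$ is independent of the starting point and orientation of $\partial\sigma$, and is the same for equivalent connections.
\end{dfn}

\begin{thm}
\label{unitarise}
Let $a$ be a $\Gl_n(\CC)$-valued connection on an expanding complex, and let $0<\eta\leq\frac12$. After replacing $a$ by an equivalent connection, there is a unitary connection $u$ with the following property. For every path $\beta$ of length $l$, the difference $a(\beta)-u(\beta)$ is the sum of a matrix of operator norm at most $(1+2\eta)^l-1$ and a matrix of rank at most $1000\,l\,\delta(a)/\eta^2$.
\end{thm}

The proof requires two lemmas. We measure the failure of $a$ to be unitary by the Hermitian matrices
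\[x_{vw}=(1-a_{wv}^*a_{wv})(1+a_{wv}^*a_{wv})^{-1},\qquad\mu_v=\sum_wm(vw)x_{vw}.\]
The eigenvalues of $x_{vw}$ are $(1-\lambda^2)/(1+\lambda^2)$, as $\lambda$ runs over the singular values of $a_{wv}$. They lie in $(-1,1)$, and are the negatives of the eigenvalues of $x_{wv}$.

\begin{lem}
\label{balance}
By passing to an equivalent connection, we may make $\|\mu\|^2:=\sum_v\|\mu_v\|^2$ arbitrarily small.
\end{lem}

\begin{proof}
For an invertible matrix $b$ with singular values $\lambda_i$, put
\[\varepsilon(b)=\log\det(1+b^*b)-\log|\det b|=\sum_i\log(\lambda_i+\lambda_i^{-1}).\]
Then $\varepsilon(b)=\varepsilon(b^{-1})\geq0$, and for Hermitian $h$ we have
\[\frac{d}{dt}\Big|_{t=0}\varepsilon(be^{-th})=\tr\big(h(1-b^*b)(1+b^*b)^{-1}\big).\]
Let $\mcE(a)=\sum m(vw)\varepsilon(a_{wv})$, summed over unoriented edges. By the preceding formula, the derivative of $\mcE((e^{th_v})_v\cdot a)$ at $t=0$ is $\sum_v\tr(h_v\mu_v)$ for any Hermitian matrices $h_v$.

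Now solve $\dot g_v=-\mu_v(g\cdot a)g_v$ with $g_v(0)=1$. Since $\mu_v$ is smooth and bounded, both $g_v$ and $g_v^{-1}$ stay bounded on finite intervals, so the solution exists for all $t\geq0$. Along it, $\frac{d}{dt}\mcE(g\cdot a)=-\|\mu(g\cdot a)\|^2$. As $\mcE\geq0$, this derivative cannot be bounded away from zero.
\end{proof}

The second lemma concerns a single face. It is here that rank is converted into a metric estimate.

\begin{lem}
\label{triangle}
Let $\sigma$ be a face with vertices $1,2,3$, and put
\[\kappa_\sigma=\langle x_{12},x_{13}\rangle+\langle x_{21},x_{23}\rangle+\langle x_{31},x_{32}\rangle.\]
Then $\|x_{ij}\|^2\leq18\kappa_\sigma+81\delta_\sigma$ for all distinct $i,j\in\{1,2,3\}$.
\end{lem}

\begin{proof}
We work in the orthogonal direct sum $V_1\oplus V_2\oplus V_3$ of three copies of $\CC^n$, writing $E_i$ for the projection onto $V_i$. For $\{i,j,k\}=\{1,2,3\}$, let $P_k$ be the orthogonal projection onto the orthogonal complement in $V_i\oplus V_j$ of the graph of $a_{ji}\colon V_i\to V_j$. This is symmetric in $i$ and $j$, and has rank $n$. The projection onto the graph itself has $(i,i)$-block $(1+a_{ji}^*a_{ji})^{-1}$, and so
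\begin{equation}
\label{blocks}
E_kP_k=P_kE_k=0,\qquad E_iP_kE_i|_{V_i}=\tfrac12(1-x_{ij}).
\end{equation}

Let $S=P_1+P_2+P_3$. Its kernel consists of the vectors $(\xi_1,\xi_2,\xi_3)$ with $\xi_j=a_{ji}\xi_i$ for all $i\neq j$, and has dimension $n-\delta_\sigma$. Thus the projection $\Pi$ onto the image of $S$ has rank $2n+\delta_\sigma$. Put $T=S-\frac32\Pi$. By \eqref{blocks},
\[\tr(P_jP_k)=\tfrac14\tr\big((1-x_{ik})(1-x_{ij})\big).\]
Since $\tr x_{ij}+\tr x_{ji}=0$, it follows that $\tr S^2=\frac92n+\frac12\kappa_\sigma$. Hence
\begin{equation}
\label{normT}
\|T\|^2=\tr S^2-9n+\tfrac94(2n+\delta_\sigma)=\tfrac12\kappa_\sigma+\tfrac94\delta_\sigma.
\end{equation}

By symmetry, it remains to prove that $\|x_{12}\|\leq6\|T\|$. Let $J=E_1-E_2$ and $D=P_2-P_1$, both of which have operator norm at most $1$. Since $\Pi P_3=P_3$, we have
\begin{equation}
\label{basic}
(P_1+P_2)P_3=(T+\tfrac12)P_3.
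\end{equation}
By \eqref{blocks} we have $P_3E_1(P_1+P_2)=P_3P_2$ and $P_3E_2(P_1+P_2)=P_3P_1$. Multiplying \eqref{basic} on the left by $P_3J$ therefore gives
\[P_3DP_3=P_3JTP_3+\tfrac12P_3JP_3.\]
On the other hand, $D$ anticommutes with $P_1+P_2-1$, because $P_1$ and $P_2$ are idempotent. Multiplying this relation on both sides by $P_3$, and using \eqref{basic} and its adjoint, we obtain
\[P_3DP_3=P_3(DT+TD)P_3.\]
Thus $P_3JP_3=2P_3(DT+TD-JT)P_3$, and $\|P_3JP_3\|\leq6\|T\|$.

Finally, $P_3E_1P_3$ has the same eigenvalues on the image of $P_3$ as $E_1P_3E_1$ has on $V_1$, both spaces having dimension $n$. Since $P_3JP_3=2P_3E_1P_3-P_3$, it follows from \eqref{blocks} that $\|P_3JP_3\|=\|x_{12}\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unitarise}]
By Lemma~\ref{balance}, we may assume that $108\|\mu\|^2<\eta^2$. Fix a vertex $v$, subtract from $w\mapsto x_{vw}$ its mean for the weights $m(vw)$, and apply Definition~\ref{expanding} to each coordinate in an orthonormal basis of the real space of Hermitian matrices. This gives
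\[2\sum_{\{w,w'\}}\langle x_{vw},x_{vw'}\rangle\leq\frac1{108}\sum_wm(vw)\|x_{vw}\|^2+\|\mu_v\|^2.\]
Writing $\Theta=\sum_v\sum_wm(vw)\|x_{vw}\|^2$ and summing over $v$, we find that $2\sum_\sigma\kappa_\sigma\leq\Theta/108+\|\mu\|^2$. Now sum Lemma~\ref{triangle} over the six oriented edges of every face, to get
\[\Theta\leq108\sum_\sigma\kappa_\sigma+486\,\delta(a)\leq\tfrac12\Theta+54\|\mu\|^2+486\,\delta(a).\]
Hence $\Theta<972\,\delta(a)+\eta^2$. As $\delta(a)$ is an integer, each $x_{vw}$ has at most $1000\,\delta(a)/\eta^2$ eigenvalues of absolute value greater than $\eta$. Its other eigenvalues correspond to singular values $\lambda$ of $a_{wv}$ with $|\lambda-1|\leq2\eta$.

Let $u_{wv}$ be the unitary factor in the polar decomposition of $a_{wv}$. These factors form a connection, and we have just proved the statement for $l=1$. The general case follows by multiplying along $\beta$, since changing one factor of a product by a matrix of rank $\rho$ changes the product by a matrix of rank at most $\rho$.
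\end{proof}

\section{Traces on fundamental groups}
\label{s:traces}

A \emph{tracial von Neumann algebra} is a von Neumann algebra equipped with a faithful normal tracial state. A \emph{trace} on a group $H$ is a positive definite, conjugation invariant function $\chi\colon H\to\CC$ with $\chi(1)=1$. The GNS construction associates to $\chi$ a tracial von Neumann algebra $\mcN$ and a homomorphism $\pi$ from $H$ to its unitary group, such that $\pi(h)$ has trace $\chi(h)$. For $|\zeta|=1$, faithfulness shows that $\pi(h)=\zeta$ if and only if $\chi(h)=\zeta$.

The purpose of this section is to find expanding complexes whose fundamental groups have many traces. The product formula used below is that of \cite{CDI}, where the required groups are obtained by other means.

\begin{pro}
\label{extend}
Let $F$ be the free group on $s_1,\dotsc,s_k$. There is an expanding complex $Y$, with closed paths $\gamma_1,\dotsc,\gamma_k$ of length $3$ at a vertex $o$, such that every trace on $F$ is the pullback of a trace on $H=\pi_1(Y,o)$ along the homomorphism $\iota\colon F\to H$ given by $s_i\mapsto\gamma_i$.
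\end{pro}

We begin by constructing $Y$. Choose a prime $p$ with $(\sqrt p+2k)/(p+1)\leq1/108$, and let $\Delta$ be the Bruhat--Tits building of $\mathrm{SL}_3(\QQ_p)$; see \cite{AB}. It is a contractible $2$-dimensional simplicial complex. Each link is the incidence graph of the projective plane of order $p$, which is connected and $(p+1)$-regular, with second largest eigenvalue $\sqrt p$.

By \cite{BH}, the group $\mathrm{SL}_3(\QQ_p)$ has a discrete cocompact subgroup $\Lambda$. Up to conjugacy, only finitely many elements of $\Lambda$ move some vertex of $\Delta$ by a distance of at most $3$. Being finitely generated and linear, $\Lambda$ is residually finite, so after passing to a normal subgroup of finite index we may assume that only the identity does so. Then $\Lambda\backslash\Delta$ is a finite simplicial complex with fundamental group $\Lambda$, and with the same links as $\Delta$.

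Choose a vertex $\tilde o$ of $\Delta$ and distinct faces $\sigma_1,\dotsc,\sigma_k$ containing it. Let $Y$ be obtained from $\Lambda\backslash\Delta$ by removing the interiors of their images. Let $o$ be the image of $\tilde o$, and $\gamma_i$ the image of a boundary path $\partial\sigma_i$ based at $\tilde o$.

\begin{lem}
\label{Y-expanding}
The complex $Y$ is expanding.
\end{lem}

\begin{proof}
Each link has lost at most $k$ edges, and each edge of $Y$ still lies in a face. Let $\xi$ be as in Definition~\ref{expanding}, and let $\bar\xi$ be its unweighted mean. Any one edge contributes at most $2\sum_w(\xi(w)-\bar\xi)^2$ to the first sum below, and so the eigenvalue bound for the original link gives
\[\sum_{\{w,w'\}}(\xi(w)-\xi(w'))^2\geq(p+1-\sqrt p-2k)\sum_w(\xi(w)-\bar\xi)^2.\]
Since $\xi$ has weighted mean zero, we also have
\[(p+1)\sum_w(\xi(w)-\bar\xi)^2\geq\sum_wm(vw)(\xi(w)-\bar\xi)^2\geq\sum_wm(vw)\xi(w)^2.\]
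Combining these and expanding the squares on the left gives the required inequality.
\end{proof}

Let $H_0$ be the kernel of $H\to\Lambda$. By van Kampen's theorem it is the normal closure of $\gamma_1,\dotsc,\gamma_k$. It is also the fundamental group of the preimage $\widetilde Y\subseteq\Delta$ of $Y$.

\begin{lem}
\label{retraction}
There is a homomorphism $\rho\colon H_0\to F$ such that $\rho(\gamma_i)=s_i$, and $\rho(h^{-1}\gamma_ih)=1$ for all $h\in H\setminus H_0$.
\end{lem}

\begin{proof}
List the faces of $\Delta$ in order of non-decreasing gallery distance from $\sigma_1$. We claim that every face $\sigma$ has an edge lying in no earlier face. Indeed, let $w$ be the Weyl distance from $\sigma_1$ to $\sigma$. The Weyl group is infinite, so there is a simple reflection $s$ with $\ell(ws)>\ell(w)$. Every other face containing the $s$-panel of $\sigma$ has Weyl distance $ws$ from $\sigma_1$, and so comes later in the list.

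We may therefore define an $F$-valued connection $b$ on $\Delta$ one face at a time, using the new edge to give each face any holonomy we like. Choose it so that $b(\partial\sigma_i)=s_i$, and $b(\partial\sigma)=1$ for all other faces. Then $b$ is flat on $\widetilde Y$, and we let $\rho$ be its holonomy. If $h\notin H_0$, the lift of $h^{-1}\gamma_ih$ travels to $\lambda\tilde o$ for some $1\neq\lambda\in\Lambda$, goes around $\lambda\sigma_i$, and returns the way it came. The face $\lambda\sigma_i$ does not contain $\tilde o$, so its holonomy is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
Let $\tau$ be a trace on $F$. Set $\chi(g)=0$ for $g\notin H_0$, and
\[\chi(g)=\prod_{hH_0\in H/H_0}\tau(\rho(h^{-1}gh))\qquad\text{for }g\in H_0.\]
Each factor depends only on the coset of $h$, as $\tau$ is conjugation invariant. An element $g\in H_0$ is a finite product of elements $h_j\gamma_{i_j}^{\pm1}h_j^{-1}$, and by Lemma~\ref{retraction} the factors indexed by cosets other than the $h_jH_0$ are equal to $1$. Thus $\chi$ is well-defined, and the same lemma shows that $\chi\circ\iota=\tau$.

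Conjugating $g$ permutes the factors, so $\chi$ is conjugation invariant. On $H_0$ it is a pointwise limit of finite products of positive definite functions, and so it is positive definite. This property is preserved under extension by zero.
\end{proof}

Recall that every homomorphism $H\to G$ is the holonomy of a flat $G$-valued connection on $Y$, which may be taken to be trivial on a spanning tree.

\section{Rank inequalities}
\label{s:inequalities}

\subsection{A non-approximable rank function}
Consider the polynomial
\[q(t)=t^4-t^3-t^2-t+1,\]
whose roots are the solutions of $t+t^{-1}=\frac12(1\pm\sqrt{13})$. Two of them are non-real and lie on the unit circle, and the largest is $1.72\ldots$. A non-real root generates a field properly containing $\QQ(\sqrt{13})$, so $q$ is irreducible over $\QQ$.

\begin{pro}
\label{salem}
Let $\gamma$ be a closed path of length $3$ in an expanding complex. For any connection $a$ of size $n$ over a field of characteristic zero,
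\[n\leq\rk q(a(\gamma))+2\cdot10^6\,\delta(a).\]
\end{pro}

\begin{proof}
We may assume that the field is finitely generated and contains the four roots of $q$. Since these are distinct, it is enough to show that $\dim\ker(a(\gamma)-\zeta)\leq432000\,\delta(a)$ for each root $\zeta$. As $q$ is irreducible, we can embed the field in $\CC$ so that $\zeta$ becomes the largest root. This changes no ranks.

Now apply Theorem~\ref{unitarise} with $\eta=1/12$. Up to conjugation, $a(\gamma)=b+b'$, where $b$ has operator norm at most $(7/6)^3<\zeta$ and $\rk b'\leq432000\,\delta(a)$. Since $b-\zeta$ is invertible, the claim follows.
\end{proof}

\begin{rem}
The analogous statement fails for a torus. For any $\zeta\neq0$, the commutator of $\operatorname{diag}(1,\zeta,\dotsc,\zeta^{n-1})$ with a cyclic shift differs from the scalar $\zeta$ by a matrix of rank at most $1$.
\end{rem}

\begin{thm}
\label{inequality}
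There are $f_1,\dotsc,f_m\in\Z\langle y_1,\dotsc,y_l\rangle$ and an integer $C\geq1$ such that
\begin{itemize}
\item[(1)] $\sum_j\rk f_j(X)\geq n/C$ for every $l$-tuple $X$ of $(n\times n)$-matrices over a field of characteristic zero, and
\item[(2)] the $f_j$ have a common zero consisting of unitary elements of a tracial von Neumann algebra $\mcN$.
\end{itemize}
\end{thm}

\begin{proof}
Take $Y$ and $\gamma=\gamma_1$ from Proposition~\ref{extend}, with $k=1$. Introduce a variable $y_{wv}$ for each oriented edge, and write $y(\beta)$ for the monomial given by a path $\beta$. Let the $f_j$ be the polynomials
\[y_{vw}y_{wv}-1,\qquad y(\partial\sigma)-1,\qquad q(y(\gamma)),\]
where $v\to w$ runs over the oriented edges and $\sigma$ over the faces of $Y$.

For (1), let $e=\sum_j\rk f_j(X)$. Choose an orientation $v\to w$ of each edge. Since $\rk X_{wv}\geq n-e$, there is an invertible matrix $a_{wv}$ with $\rk(a_{wv}-X_{wv})\leq e$. Put $a_{vw}=a_{wv}^{-1}$. Then $X_{vw}-a_{vw}=(X_{vw}a_{wv}-1)a_{vw}$ has rank at most $2e$. Hence $\rk(a(\beta)-X(\beta))$ is at most $2e$ times the length of $\beta$, for any path $\beta$. It follows that $\delta(a)$ and $\rk q(a(\gamma))$ are bounded by multiples of $e$ depending only on $Y$, and we conclude by Proposition~\ref{salem}.

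For (2), let $\zeta$ be a root of $q$ on the unit circle. Then $s_1^j\mapsto\zeta^j$ is a trace on $F$, so there is a trace $\chi$ on $H$ with $\chi(\gamma)=\zeta$. Its GNS representation satisfies $\pi(\gamma)=\zeta$, and a flat connection with holonomy $\pi$ is the required zero.
\end{proof}

For a rectangular matrix $P$ over $\mcN$, let $\rk_\mcN P$ be the trace of the support projection of $P^*P$, where the trace of a matrix is the sum of the traces of its diagonal entries. This is a Sylvester rank function; see \cite[Ch.~1]{Lueck}. In particular, $\rk_\mcN$ is additive on direct sums, subadditive on sums, and does not increase under multiplication on either side. It agrees with the usual rank on scalar matrices, and vanishes only on zero matrices. It is also lower semicontinuous in the norm topology, since
\[\rk_\mcN P=\sup_{t>0}\,\tr\big(P^*P(t+P^*P)^{-1}\big).\]

Pulling $\rk_\mcN$ back along the zero in (2) gives a Sylvester rank function on $\CC\langle y_1,\dotsc,y_l\rangle$ which vanishes on each $f_j$, and so is not approximable by (1). For the same reason, the subalgebra of $\mcN$ generated by this zero has no unital homomorphism to a rank ultraproduct of complex matrix algebras, and so is not linear sofic.

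\subsection{Linear sofic groups}
We record a second application, which is not needed later. A countable group is \emph{linear sofic} if it embeds in a metric ultraproduct of groups $\Gl_n(\CC)$ with the metrics $\rk(g-h)/n$. It is \emph{hyperlinear} if it embeds in a metric ultraproduct of unitary groups with the metrics $\|g-h\|/\sqrt n$.

\begin{cor}
\label{groups}
Every finitely generated group which is not hyperlinear embeds in a finitely generated group which is not linear sofic.
\end{cor}

\begin{proof}
Let $\Gamma$ be such a group. Some $g\neq1$ is killed by every homomorphism from $\Gamma$ to an ultraproduct of unitary groups, since otherwise weighted direct sums would give an embedding. Let $\Gamma'=(\Z/2)\wr\Gamma$, and let $z$ generate one of the copies of $\Z/2$. Then $zgzg^{-1}$ has order $2$, and is killed by every such homomorphism from $\Gamma'$. Write $\Gamma'=F/R$ with $F$ free of finite rank, and let $w\in F$ represent this element.

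Apply Proposition~\ref{extend} to the characteristic function of $R$. The resulting homomorphism $\pi\iota$ has kernel $R$, so $\Gamma'$ embeds in $G=\pi(H)$. Suppose that $G$ is linear sofic. Lifting a flat connection with holonomy $\pi$ gives a sequence of complex connections $a$, of sizes $n$, such that along an ultrafilter $\delta(a)=o(n)$, and $\rk(a(\iota s)-1)=o(n)$ if and only if $s\in R$.

Call a sequence of matrices \emph{negligible} if it is the sum of one of operator norm $o(1)$ and one of rank $o(n)$. A sequence bounded in operator norm is negligible if and only if its norm $\|\cdot\|$ is $o(\sqrt n)$. By Theorem~\ref{unitarise}, with $\eta$ tending slowly to zero, we may assume that there are unitary connections $u$ such that $a(\beta)-u(\beta)$ is negligible for every path $\beta$. Then $s\mapsto u(\iota s)$ defines a homomorphism from $\Gamma'$ to an ultraproduct of unitary groups, which must kill $w$.

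Thus, for $b=a(\iota w)$, the sequence $b-1$ is negligible, and so $\dim\ker(b+1)=o(n)$. Since $w^2\in R$, we also have $\rk(b^2-1)=o(n)$. Hence $\rk(b-1)=o(n)$, contradicting $w\notin R$.
\end{proof}

\section{Matrices over wild algebras}
\label{s:wild}

In this section $\K$ is any algebraically closed field. Recall that a finite-dimensional algebra $A$ is \emph{wild} if there is an $A$-$\K\langle x,y\rangle$-bimodule, free of finite rank on the right, whose tensor functor preserves indecomposability and reflects isomorphism classes of finite-dimensional modules. Fix $g\geq1$, and put
\[L=\K[x_1,\dotsc,x_g]/(x_1,\dotsc,x_g)^2,\qquad\omega=\sum_{i=1}^gx_i\otimes x_i\in L\otimes L.\]
We call two matrices \emph{equivalent} if they differ by left and right multiplication by invertible matrices. The goal of the section is the following statement.

\begin{pro}
\label{wild}
If $A$ is wild, then there are an algebra homomorphism $\varphi\colon A\to\Mat_b(L)$, a matrix $\Xi$ over $A\otimes L$, and integers $e\geq1$ and $e'\geq0$, such that $(\varphi\otimes1)(\Xi)$ is equivalent over $L\otimes L$ to the direct sum of $\omega I_e$, $I_{e'}$ and a zero matrix.
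\end{pro}

Let $R=\K[t_0,\dotsc,t_g]$. Composing the functor from the definition with Brenner's embedding \cite{Bre} of $R$-modules into $\K\langle x,y\rangle$-modules, we obtain an $A$-$R$-bimodule $B$, free of finite rank $b$ over $R$, such that $B\otimes_R-$ reflects isomorphism classes of finite-dimensional modules. This functor is exact, and has left adjoint $B^\vee\otimes_A-$, where $B^\vee=\Hom_R(B,R)$. The $R$-bimodule $D=B^\vee\otimes_AB$ is finitely generated, and the counit is induced by the evaluation map $\ev\colon D\to R$.

The splitting argument in the next proof is in the spirit of a result of Nagase used by Gregory and Prest \cite{GP}.

\begin{lem}
\label{central}
There is $z\in D$ such that $\ev(z)\neq0$ and $t_iz=zt_i$ for all $i$.
\end{lem}

\begin{proof}
Define $\theta\colon D\to D^{g+1}$ by $\theta(z)=(t_iz-zt_i)_i$. By generic freeness for the right action of $R$, there is a maximal ideal $\mathfrak m$ such that $\Tor_1^R(\coker\theta,S)=0$, where $S=R/\mathfrak m$. Put $W=D\otimes_RS$, a finitely generated left $R$-module, and write $\bar\theta=\theta\otimes S$ and $\epsilon=\ev\otimes S$. The vanishing of $\Tor_1$ implies that $\ker\theta\to\ker\bar\theta$ is surjective. So it suffices to find $w\in W$ with $\bar\theta(w)=0$ and $\epsilon(w)=1$.

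The map $\epsilon\colon W\to S$ is a counit, so it becomes a split epimorphism after applying $B\otimes_R-$. The same is then true of the induced surjection $\epsilon_j\colon W/\mathfrak m^jW\to S$, for each $j\geq1$. Since $B\otimes_R-$ reflects isomorphism classes, we deduce that $W/\mathfrak m^jW\cong S\oplus\ker\epsilon_j$. Applying $\Hom_R(S,-)$ and counting dimensions shows that $\epsilon_j$ splits.

Thus there is $w_j\in W$ with $\epsilon(w_j)=1$ and $\bar\theta(w_j)\in\mathfrak m^jW^{g+1}$. For large $j$, the Artin--Rees lemma gives $\bar\theta(w_j)\in\bar\theta(\mathfrak mW)$, and subtracting a suitable element of $\mathfrak mW$ from $w_j$ yields $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wild}]
Let $R'=\K[s_0,\dotsc,s_g]$ and $\Sigma=R\otimes R'$, and consider the irreducible polynomial
\[f=t_0+s_0+\sum_{i=1}^gt_is_i\in\Sigma.\]
For any $(A\otimes R')$-module $\mcU$, we view $B^\vee\otimes_A\mcU$ as a $\Sigma$-module, with $R$ acting on the first factor. For $\mcU_\infty=B\otimes_R\Sigma/(f)$, this module is $D\otimes_R\Sigma/(f)$. With $z$ as in Lemma~\ref{central}, the element $z\otimes1$ is killed by $f$, and has non-zero image under the $\Sigma$-linear map $\ev\otimes1$ to $\Sigma/(f)$. Tensor products commute with directed colimits, so for some finitely generated $(A\otimes R')$-submodule $\mcU\subseteq\mcU_\infty$, the finitely generated $\Sigma$-module $B^\vee\otimes_A\mcU$ also has an element killed by $f$ with non-zero image in $\Sigma/(f)$.

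Localising at the prime $(f)$, we obtain a module over a discrete valuation ring having the residue field as a direct summand. Hence there is $h\notin(f)$ such that
\[(B^\vee\otimes_A\mcU)_h\cong(\Sigma_h/(f))^e\oplus\bigoplus_j\Sigma_h/\mathfrak a_j,\]
with $e\geq1$ and $\mathfrak a_j\subseteq(f^2)$. Choose a point $(\bar t,\bar s)$ at which $f$ vanishes and $h$ does not. Define homomorphisms $R\to L$ and $R'\to L$ by
\begin{align*}
t_0&\mapsto\bar t_0-\sum_{i=1}^g\bar s_ix_i,&t_i&\mapsto\bar t_i+x_i\quad(i\geq1),\\
s_0&\mapsto\bar s_0-\sum_{i=1}^g\bar t_ix_i,&s_i&\mapsto\bar s_i+x_i\quad(i\geq1).
\end{align*}
Their tensor product $\Sigma\to L\otimes L$ sends $f$ to $\omega$, and $h$ to a unit. Since $\omega^2=0$, base change shows that
\[(L\otimes_RB^\vee)\otimes_A(\mcU\otimes_{R'}L)\]
is the direct sum of $((L\otimes L)/(\omega))^e$ and a free module.

Let $\varphi$ be the composition $A\to\Mat_b(R)\to\Mat_b(L)$ given by a basis of $B$, and let $\Xi$ be a presentation matrix of $\mcU\otimes_{R'}L$ over $A\otimes L$. Then $(\varphi\otimes1)(\Xi)$ presents the displayed module. Over the local ring $L\otimes L$, every presentation matrix is equivalent to the direct sum of a minimal one, an identity matrix and a zero matrix, and the result follows.
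\end{proof}

\section{Rank varieties and orbit closures}
\label{s:orbits}

From now on $\K$ is algebraically closed of characteristic zero. We first rewrite Theorem~\ref{inequality} in terms of matrix pencils. We keep its notation, and take $g=l+1$ in the definition of $L$. Let $w_1,\dotsc,w_l\in\mcN$ be the common zero of the $f_j$, and set $w_g=1$.

\begin{lem}
\label{pencils}
There are $L$-modules $V$ and $V'$ of the same dimension, on which the $x_i$ act by integer matrices $V_i$ and $V'_i$, such that
\begin{itemize}
\item[(1)] $\rk\sum_iV_i\otimes W_i\geq\rk\sum_iV'_i\otimes W_i$ for all rectangular matrices $W_1,\dotsc,W_g$ over $\K$ of a common size, and
\item[(2)] $\rk_\mcN\sum_iV'_i\otimes w_i=1+\rk_\mcN\sum_iV_i\otimes w_i$.
\end{itemize}
\end{lem}

\begin{proof}
We use Higman's linearisation trick: over any ring, the matrices $\left(\begin{smallmatrix}x+yz&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}x&y\\-z&1\end{smallmatrix}\right)$ are equivalent. Applying this repeatedly, we find $k\geq0$ and integer matrices $\Phi_1,\dotsc,\Phi_g$ such that $\operatorname{diag}(f_1,\dotsc,f_m)\oplus I_k$ is equivalent over $\Z\langle y_1,\dotsc,y_l\rangle$ to $\Phi_g+\sum_{i\leq l}\Phi_iy_i$. In particular, $\rk_\mcN\sum_i\Phi_i\otimes w_i=k$.

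Given matrices $W_i$, let $n=\rk W_g$, choose $G$ and $G'$ with $GW_gG'=I_n$, and put $X_i=GW_iG'$. By Theorem~\ref{inequality}(1),
\begin{equation}
\label{pencil-inequality}
\rk\sum_i\Phi_i\otimes W_i\geq kn+\sum_j\rk f_j(X)\geq(k+1/C)\rk W_g.
\end{equation}
Let $V$ be the direct sum of $C$ copies of the module on which $x_i$ acts by $\left(\begin{smallmatrix}0&\Phi_i\\0&0\end{smallmatrix}\right)$, and let $V'$ be the direct sum of $Ck+1$ copies of $L/(x_1,\dotsc,x_l)$. These satisfy (1) and (2). Adding copies of the simple module, which affects none of the ranks, makes their dimensions equal.
\end{proof}

We can now prove our main result.

\begin{thm}
\label{main}
Let $A$ be a wild $\K$-algebra. Then there are $A$-modules $M$ and $N\in\mcC_M$, and a constant $c>0$, such that $\dist(N^r\oplus Z,X)\geq cr$ for every $r\geq1$, every $A$-module $Z$ and every $X\in\clorbit{M^r\oplus Z}$.
\end{thm}

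\begin{proof}
Take $\varphi$ and $\Xi$ from Proposition~\ref{wild}, and $V$ and $V'$ from Lemma~\ref{pencils}. Let $M=V^b$ and $N=(V')^b$, with $A$ acting via $\varphi$.

We first check that $N\in\mcC_M$. For any $A$-module $U$ we have
\[\Hom_A(U,M)\cong\Hom_L(L^b\otimes_AU,V).\]
A minimal presentation of the $L$-module $L^b\otimes_AU$, with $n$ generators say, is given by a matrix $\sum_iW_ix_i$. Hence
\[[U,M]=n\dim V-\rk\sum_iV_i\otimes W_i,\]
and similarly for $N$. By Lemma~\ref{pencils}(1), we have $[U,M]\leq[U,N]$. Taking $U$ projective, and using $\dim M=\dim N$, we see that $M$ and $N$ have the same dimension vector. Thus $N\in\mcC_M$.

Choose a basis $(\alpha_j)$ of $A$, and write $\Xi=\sum_j\alpha_j\otimes\Xi_j$, where the $\Xi_j$ are matrices over $L$ with $\ell$ rows. We claim that $c=1/(2\ell\dim A)$ has the required property. Fix $r$, $Z$ and $X$. All of the data chosen so far is defined over a countable algebraically closed subfield of $\K$, which embeds in $\CC$. Ranks and membership of orbit closures are unaffected by extensions of algebraically closed fields, so we may assume that $\K=\CC$.

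Define $\psi\colon L\to\Mat_2(\mcN)$ by $\psi(x_i)=\left(\begin{smallmatrix}0&w_i\\0&0\end{smallmatrix}\right)$, and for an $A$-module $U$ put
\[\rho(U)=\rk_\mcN\sum_jU(\alpha_j)\otimes\psi(\Xi_j).\]
This depends only on the isomorphism class of $U$, and is additive on direct sums. By Proposition~\ref{wild},
\[\rho(M)=e\rk_\mcN\sum_iV_i\otimes w_i+2e'\dim V,\]
and similarly for $N$. So $\rho(N)=\rho(M)+e$ by Lemma~\ref{pencils}(2).

The function $\rho$ is lower semicontinuous in the Euclidean topology, and the Euclidean and Zariski closures of an orbit agree. Therefore
\[\rho(X)\leq\rho(M^r\oplus Z)=\rho(N^r\oplus Z)-er.\]
On the other hand, $\rk_\mcN(P\otimes\psi(\Xi_j))\leq2\ell\rk P$ for any complex matrix $P$, and so subadditivity gives
\[\rho(N^r\oplus Z)-\rho(X)\leq2\ell\dim A\cdot\dist(N^r\oplus Z,X).\]
Since $e\geq1$, the claim follows.
\end{proof}

The theorem may also be read purely in terms of degenerations.

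\begin{cor}
Let $M$, $N$ and $c$ be as in Theorem~\ref{main}. If $M^r\oplus E\oplus Z$ degenerates to $N^r\oplus E'\oplus Z$ for some modules $E$, $E'$ and $Z$, then $\dim E\geq cr$.
\end{cor}

\begin{proof}
The modules $E$ and $E'$ have the same dimension vector, and the distance from $N^r\oplus E\oplus Z$ to $N^r\oplus E'\oplus Z$ is at most $\dim E$. Apply Theorem~\ref{main} with $E\oplus Z$ in place of $Z$.
\end{proof}

\section{Example}
\label{s:example}

\subsection{A generalised Kronecker quiver}
Let $A$ be the path algebra of the quiver with two vertices and $g$ parallel arrows, with $g$ as in Section~\ref{s:orbits}. Here Proposition~\ref{wild} is not needed. Let $M$ be the direct sum of $C$ copies of the representation $(\Phi_1,\dotsc,\Phi_g)$, and let $N$ be the direct sum of $Ck+1$ copies of the representation $(0,\dotsc,0,1)$ of dimension vector $(1,1)$. Add simple summands to both, so that their dimension vectors agree.

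For each $U$ there are matrices $W_i$ such that $[U,X]+\rk\sum_iX_i\otimes W_i$ depends only on the dimension vector of $X$. Thus $N\in\mcC_M$ by \eqref{pencil-inequality}. However, the function $\rho(X)=\rk_\mcN\sum_iX_i\otimes w_i$ takes the values $\rho(M)=Ck$ and $\rho(N)=Ck+1$. The last part of the proof of Theorem~\ref{main} then gives
\[\dist(N^r\oplus Z,\clorbit{M^r\oplus Z})\geq r/g\]
for all $r$ and $Z$.

\subsection{Other quivers}
For a connected acyclic quiver $Q$, only the two extremes occur. If $Q$ is Dynkin or extended Dynkin, then $\mcC_M=\clorbit{M}$ for every representation $M$ \cite{Bo,Zw1}. Otherwise $\K Q$ is wild, and Theorem~\ref{main} applies. For the $n$-subspace quiver studied in \cite{PS}, the first case is $n\leq4$ and the second is $n\geq5$.

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

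\bibitem{AP} G.~Arzhantseva and L.~P\u{a}unescu, \emph{Linear sofic groups and algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. STOC 2011.

\bibitem{Bo} K.~Bongartz, \emph{Degenerations for representations of tame quivers}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{28} (1995).

\bibitem{BH} A.~Borel and G.~Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. \textbf{298} (1978).

\bibitem{BCLV} L.~Bowen, M.~Chapman, A.~Lubotzky and T.~Vidick, \emph{The Aldous--Lyons conjecture I}, arXiv:2408.00110; L.~Bowen, M.~Chapman and T.~Vidick, \emph{The Aldous--Lyons conjecture II}, arXiv:2501.00173.

\bibitem{Bre} S.~Brenner, \emph{Decomposition properties of some small diagrams of modules}, Symposia Math. \textbf{13} (1974).

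\bibitem{CDI} I.~Chifan, D.~Drimbe and A.~Ioana, \emph{Embedding universality for $\mathrm{II}_1$ factors with property (T)}, Adv. Math. \textbf{417} (2023).

\bibitem{CBS} W.~Crawley-Boevey and J.~Sauter, \emph{On quiver Grassmannians and orbit closures for representation-finite algebras}, Math. Z. \textbf{285} (2017).

\bibitem{DGLT} M.~De~Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma \textbf{8} (2020).

\bibitem{DKMV} H.~Derksen, I.~Klep, V.~Makam and J.~Vol\v{c}i\v{c}, \emph{Ranks of linear matrix pencils separate simultaneous similarity orbits}, arXiv:2109.09418.

\bibitem{DGOS} Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi, \emph{Rank bounds for design matrices with block entries and geometric applications}, Discrete Anal. (2018).

\bibitem{Elek} G.~Elek, \emph{Infinite dimensional representations of finite dimensional algebras and amenability}, Math. Ann. \textbf{369} (2017).

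\bibitem{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. (2) \textbf{97} (1973).

\bibitem{Ger} M.~Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. (2) \textbf{73} (1961).

\bibitem{GP} L.~Gregory and M.~Prest, \emph{Representation embeddings, interpretation functors and controlled wild algebras}, arXiv:1411.3221.

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem{Lueck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Nor} N.~Nornes, \emph{Module degenerations and finite field extensions}, arXiv:1506.05832.

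\bibitem{PS} M.~Pressland and J.~Sauter, \emph{On quiver Grassmannians and orbit closures for gen-finite modules}, arXiv preprint, 2018.

\bibitem{Rie} C.~Riedtmann, \emph{Degenerations for representations of quivers with relations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986).

\bibitem{Sch} A.~H.~Schofield, \emph{Representations of rings over skew fields}, London Math. Soc. Lecture Note Ser. 92, Cambridge Univ. Press, 1985.

\bibitem{Sma} S.~O.~Smal\o, \emph{Degenerations of representations of associative algebras}, Milan J. Math. \textbf{76} (2008).

\bibitem{Thom} A.~Thom, \emph{Sofic groups and Diophantine approximation}, Comm. Pure Appl. Math. \textbf{61} (2008).

\bibitem{Wang} M.-T.~Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. \textbf{50} (1998).

\bibitem{Zuk} A.~\.Zuk, \emph{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{323} (1996).

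\bibitem{Zw1} G.~Zwara, \emph{Degenerations for modules over representation-finite algebras}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem{Zw2} G.~Zwara, \emph{Unibranch orbit closures in module varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002).

\end{thebibliography}

\end{document}
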